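\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\baselineskip=17pt

\title[products of cyclotomic polynomials]{A lower bound for products of cyclotomic polynomials on the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $P(z)=\prod_{d\in D}(1-z^d)^{j_d}$ be a polynomial with $N$ bounded nonzero exponents $j_d$ and degree at most $\exp((\log N)^{O(1)})$. We prove that the height of $P$ and its maximum on the unit circle are at least $\exp(N^{c/(\log\log N)^{16}})$. In particular this applies to the Erd\H{o}s--Szekeres products of distinct factors. The proof rests on a theorem about majorants of exponential sums with integer coefficients.
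\end{abstract}

\subjclass{11C08, 11B30, 42A05}

\keywords{cyclotomic polynomial, unit circle, Erd\H{o}s--Szekeres product, Chowla's cosine problem, Wiener norm}

\maketitle

\section{Introduction and earlier results}

Up to sign, every nonconstant product of cyclotomic polynomials can be written in exactly one way as
\begin{equation}\label{e: P}
P(z)=\prod_{d\in D}(1-z^d)^{j_d},
\end{equation}
where $D$ is a finite set of positive integers and the $j_d$ are nonzero integers of either sign. Put
$$N=|D|,\qquad J=\max_{d\in D}|j_d|,\qquad n=\deg P,\qquad L_P=\max_{|z|=1}|P(z)|,$$
and let $A_P$ be the largest absolute value of a coefficient of $P$. Then
$$L_P/(n+1)\le A_P\le L_P.$$
Bzd\k{e}ga \cite{Bzdega} estimated products \eqref{e: P} on the unit circle when $D$ consists of divisors of a square free number with a given number of prime factors. He found the sharp constants for the maximum of binary and ternary cyclotomic polynomials. We ask how large $L_P$ must be when $N$ is large and $D$ has no prescribed structure. Two special cases have a long history.

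For the cyclotomic polynomial $\Phi_m$ we have $N=2^{\omega(m)}$ and $J=1$. Konyagin, Maier and Wirsing \cite{KMW} proved that its height exceeds $\exp((\log m)^{(C\log2)/2-\epsilon})$ if $m$ is large and $\omega(m)\ge C\log\log m$, where $C>2/\log 2$.

The case of positive exponents is the problem of Erd\H{o}s and Szekeres \cite{ES}. Let $f(N)$ be the least maximum on the unit circle of a product of $N$ binomials $1-z^d$, and let $f_*(N)$ be the same quantity for distinct binomials. Erd\H{o}s and Szekeres showed that $f(N)\ge\sqrt{2N}$, and Tang \cite{Tang} improved this to $2\sqrt N$. Erd\H{o}s asked whether $\log f(N)\ge N^c$. Belov and Konyagin \cite{BK} gave a negative answer, $\log f(N)\ll(\log N)^4$, using repeated factors.

For distinct factors the question is open. Bourgain and Chang \cite{BC} constructed sets $D$ with $\max D\ll N$ and $\log L_P\le N^{1/2+o(1)}$. They also proved lower bounds for sets which are dense in $[1,\max D]$ or contain a large dissociated subset. For general sets, even with $\max D\le N^{10}$, we know of no published lower bound for $L_P$ that exceeds every power of $N$.

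A related problem is Chowla's cosine problem. Bedert \cite{Bedert} and, independently, Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} proved that
\begin{equation}\label{e: Chowla}
-\min_x\sum_{d\in D}\cos(2\pi dx)\gg N^c;
\end{equation}
see \cite{Shankar} for one of the later improvements of the exponent. This does not apply directly to $\log|P|$. Every factor of $P$ contributes all of its harmonics, so the Fourier coefficients of $\log|P|$ do not lie in a discrete set. The harmonics can be removed by M\"obius inversion, but the one-sided bound is then lost.

\section{Main results}

\begin{theorem}\label{t: main}
Let $P$ be a polynomial of the form \eqref{e: P} and let $\lambda=J(\log\log(n+100))^2$. Then
$$\log N\ll\lambda^8\big(\lambda^2+\log(2+\log L_P)\big),$$
with an absolute implied constant.
\end{theorem}

The degree enters only through its iterated logarithm. This has the following consequences.

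\begin{theorem}\label{t: cases}
Let $B\ge1$ be fixed and let $N\to\infty$.
\begin{itemize}
\item[(i)] If $J\le B$ and $n\le\exp((\log N)^B)$, then for some $c=c(B)>0$ we have
$$L_P\ge A_P\ge\exp\left(N^{c/(\log\log N)^{16}}\right).$$
\item[(ii)] If $J$ and $\log\log n$ are at most $(\log N)^{o(1)}$, then
$$\log\log L_P\ge(\log N)^{1-o(1)}.$$
\item[(iii)] If $J\le B$ and $A_P\le n^B$, then $\log N\ll_B(\log\log n)^{20}$.
\end{itemize}
\end{theorem}

Thus for large $N$ and \emph{all} integers $1\le d_1<\ldots<d_N\le\exp((\log N)^B)$,
$$\max_{|z|=1}\prod_{i=1}^N|1-z^{d_i}|\ge\exp\left(N^{c/(\log\log N)^{16}}\right).$$
By the examples of Bourgain and Chang, the exponent $c/(\log\log N)^{16}$ cannot be replaced by a constant greater than $1/2$, and the exponent $1$ in (ii) is best possible. The products of Belov and Konyagin show that a restriction on $J$ is needed.

We fall short of the bound $\log f_*(N)\ge N^c$ in two respects. A power of $\log\log N$ is lost, and Theorem \ref{t: main} gives nothing once $\log\log n\ge(\log N)^{1/20}$.

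What survives the M\"obius inversion is a majorant of the cosine sum, all of whose nonconstant Fourier coefficients are small. We show that this information is enough. Write $e(x)=e^{2\pi ix}$ and $W_t=\int_0^1W(x)e(-tx)\,dx$.

\begin{theorem}\label{t: majorant}
Let $2\le K\le M$. Let $\nu:\Z\to\Z$ be nonzero at exactly $N\ge1$ points, with $|\nu|\le K$. Suppose that an integrable function $W$ of period $1$ satisfies
$$\Big|\sum_a\nu(a)e(ax)\Big|\le W(x)\ \text{ a.e.},\qquad W_0\le M,\qquad |W_t|\le K\ \text{ for }t\ne0.$$
Then $\log N\ll K^8(K^2+\log M)$.
\end{theorem}

If a real function $T$ satisfies $T\ge-h$, where $h\ge0$, then $|T|\le T+2h$. Hence the case $K=2$ already contains \eqref{e: Chowla}. The essential point for us is the polynomial dependence on $K$.

\section{Preliminaries}

The letter $C$ stands for a positive absolute constant which may change from one occurrence to the next. Constants implied by $\ll$ are absolute. Until the end of Section \ref{s: majorant} we fix $\nu$, $W$, $K$ and $M$ as in Theorem \ref{t: majorant}.

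We first pass to a finite group. Let $T(x)=\sum_a\nu(a)e(ax)$. The Fej\'er means of $T$ converge to $T$ uniformly and are dominated by those of $W$. So we may replace $W$ by one of its Fej\'er means plus $1$, and $M$ by $M+1$. From now on $W$ is a trigonometric polynomial. Choose a prime $q>16K^2N$ which exceeds twice the degrees of $T$ and $W$, and regard $\nu$ as a function on $\Z_q=\Z/q\Z$.

For a function $f$ on $\Z_q$ we put
$$\hat f(\theta)=\frac1q\sum_af(a)e(-a\theta/q),\qquad \|f\|_A=\sum_\theta|\hat f(\theta)|,$$
$$\|f\|^2=\langle f,f\rangle=\sum_a|f(a)|^2=q\sum_\theta|\hat f(\theta)|^2.$$
The Wiener norm $\|\cdot\|_A$ is submultiplicative and dominates the supremum norm. The support of $\hat f$ is called the spectrum of $f$. We write
$$w(\theta)=|\hat\nu(\theta)|,\qquad \nu_E(a)=\sum_{\theta\in E}\hat\nu(\theta)e(a\theta/q)\quad\text{for }E\subset\Z_q.$$
Then $w(\theta)\le W(\theta/q)/q$, so $\|\nu\|_A\le M$.

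For a probability measure $\pi$ on $\Z_q$ define its \emph{overlap function}
$$\phi_\pi(\theta)=\sum_x\sqrt{\pi(x)\pi(x+\theta)}.$$
It is even and takes values in $[0,1]$. By orthogonality
\begin{equation}\label{e: rho}
\phi_\pi(\theta)=\sum_t\rho_\pi(t)e(t\theta/q),\qquad
\rho_\pi(t)=\frac1q\Big|\sum_x\sqrt{\pi(x)}\,e(xt/q)\Big|^2,
\end{equation}
and $\rho_\pi$ is a probability measure. We call $\pi$ \emph{thin} if its support has at most $q/M$ elements. Apart from the bound $\|\nu\|_A\le M$, the majorant is used only in the next lemma.

\begin{lemma}\label{l: thin}
If $\pi$ is thin, then $\rho_\pi(0)\le\frac12$ and $\sum_\theta w(\theta)\phi_\pi(\theta)\le2K$.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $\rho_\pi(0)\le1/M$. By \eqref{e: rho},
$$\sum_\theta w(\theta)\phi_\pi(\theta)\le\frac1q\sum_\theta W(\theta/q)\phi_\pi(\theta)=\sum_{|t|<q/2}\rho_\pi(t)W_{-t}\le1+K.\qedhere$$
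\end{proof}

The plan is to contradict Lemma \ref{l: thin} by a convolution of many measures, chosen one at a time. At each stage, the frequencies at which the overlap is already close to $1$ define a function $g=\nu_E$ with $\|g\|_A\ll K$. Either $g$ approximates $\nu$ badly on a substantial part of the support of $\nu$, or $g$ is far from the integers on a large set. In both cases $\nu-g$ is large on a set that we can isolate, and this provides the next measure. The comparison of an integer valued function with a slowly varying approximant goes back to Green and Konyagin \cite{GK} and Green and Sanders \cite{GS}.

To keep the convolution thin we use the Balog--Szemer\'edi--Gowers theorem combined with Pl\"unnecke's inequality; see \cite[Sections 2.5 and 6.5]{TV}. Here $r\Omega$ is the $r$-fold sumset of $\Omega$.

\begin{proposition}\label{p: BSG}
Let $Q\ge2$ and let $\Delta$ be a nonempty subset of a finite abelian group in which $x_1+x_2=x_3+x_4$ has at least $|\Delta|^3/Q$ solutions. Then some $\Omega\subset\Delta$ satisfies $|\Omega|\ge Q^{-C}|\Delta|$ and $|r\Omega|\le Q^{Cr}|\Omega|$ for all $r\ge1$.
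\end{proposition}

\section{Overlaps of convolutions}

In this section we show that overlaps accumulate under convolution. We use a weighted form of the decomposition into Bernoulli variables that underlies Mineka's coupling \cite{Mineka}.

\begin{lemma}\label{l: convolution}
Let $1\le j\le m$, let $\pi_1,\ldots,\pi_j$ be probability measures on $\Z_q$ and let $\pi=\pi_1*\ldots*\pi_j$. Fix $\theta$ and put $S=\sum_i\phi_{\pi_i}(\theta)$. Then
\begin{itemize}
\item[(i)] $\phi_\pi(\theta)\gg\min\{1,S/\sqrt m\}$,
\item[(ii)] $1-\phi_\pi(\theta)\ll\sqrt m/S$ if $S>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Independently for each $i$, choose $x_i\in\Z_q$ with probability $\frac12(\pi_i(x_i)+\pi_i(x_i+\theta))$. Then choose $\epsilon_i\in\{0,1\}$, equal to $1$ with probability
$$p_i=\frac{\pi_i(x_i+\theta)}{\pi_i(x_i)+\pi_i(x_i+\theta)}.$$
The law of $x_i+\epsilon_i\theta$ is $\pi_i$. The variables $\xi_i=\sqrt{p_i(1-p_i)}$ are independent, and $\E\xi_i=\frac12\phi_{\pi_i}(\theta)$.

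Given $x_1,\ldots,x_j$, let $b(r)$ be the conditional probability that $\sum_i\epsilon_i=r$. Then
$$\pi(y)=\E\sum_rb(r),\qquad \pi(y+\theta)=\E\sum_rb(r+1),$$
where both sums run over the integers $r$ with $\sum_ix_i+r\theta=y$. By the Cauchy--Schwarz inequality,
$$\phi_\pi(\theta)\ge\E\beta,\qquad\text{where}\quad\beta=\sum_{r\in\Z}\sqrt{b(r)b(r+1)}.$$
Put $V=\sum_i\xi_i^2$. We claim that
\begin{equation}\label{e: beta}
\beta\gg\min\{1,\sqrt V\},\qquad 1-\beta\ll1/\sqrt V.
\end{equation}

The polynomial $\sum_rb(r)z^r=\prod_i(1-p_i+p_iz)$ has only real zeros, so the sequence $b$ is unimodal. Therefore
$$\beta\ge\sum_r\min\{b(r),b(r+1)\}=1-\max_rb(r).$$
Since $|1-p_i+p_ie(u)|^2=1-\xi_i^2|1-e(u)|^2$, we have
$$\max_rb(r)\le\int_0^1\exp\left(-\tfrac12V|1-e(u)|^2\right)du.$$
The integral is $\ll1/\sqrt V$, and it is bounded away from $1$ for $V\ge\frac14$.

It remains to prove the first part of \eqref{e: beta} for $V<\frac14$. The sum of the numbers $\min\{p_i,1-p_i\}$ lies in $[V,2V]$. So with conditional probability at least $\frac12$ every $\epsilon_i$ takes its more likely value, and with conditional probability at least $V/2$ exactly one of them does not. Hence for some $r$ we have $b(r)\ge\frac12$ and $b(r-1)+b(r+1)\ge V/2$. This gives $\beta\ge\sqrt{V/8}$ and proves \eqref{e: beta}.

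Now let $Z=m^{-1/2}\sum_i\xi_i$. Then $Z\le\sqrt V$, the mean of $Z$ is $s=S/(2\sqrt m)$, and the variance of $Z$ is at most $s$. We apply the inequality $\min\{1,z\}\ge z-z^2/4$ to $z=Z$ if $s\le1$, and to $z=Z/s$ if $s>1$. In both cases
$$\E\min\{1,Z\}\ge\tfrac12\min\{1,s\},$$
which gives (i). By Chebyshev's inequality, $Z<s/2$ has probability at most $4/s$. Thus \eqref{e: beta} yields $\E(1-\beta)\ll1/s$, which gives (ii).
\end{proof}

\section{Small Wiener norm: intermediate values}

A function which changes slowly in one direction cannot pass from large to small values without taking intermediate ones. If its Wiener norm is small, then it takes them on a substantial part of a single translate of a given set.

\begin{lemma}\label{l: intermediate}
Let $B\ge1$ and let $g$ be a real function on $\Z_q$ with $\|g\|_A\le B$ and $\sum_a|g(a)|<q/4$. Assume that for some $t\ne0$
$$|g(a+t)-g(a)|\le\tfrac14\qquad\text{for all }a.$$
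Let $\sigma$ be a probability measure supported on $\{y:g(y)>\frac12\}$. Then for some $a$ we have
$$\sigma\left\{y:\left|g(a+y)-\tfrac12\right|\le\tfrac14\right\}\ge\exp(-CB^2).$$
\end{lemma}

\begin{proof}
Denote the set on the left by $Z_a$ and let $h=\lfloor30B^2\rfloor+1$. Suppose, for a contradiction, that $\sigma(Z_a)<3^{-h}/10$ for all $a$. For a set $Y$ of positive measure let $\sigma_Y$ be $\sigma$ conditioned on $Y$, and put
$$v_Y(\theta)=\sum_y\sigma_Y(y)e(y\theta/q),\qquad I(v)=\sum_\theta|\hat g(\theta)|\,|v(\theta)|^2.$$
Clearly $0\le I(v_Y)\le B$. We show that every $Y$ with $\sigma(Y)\ge3^{-h}$ has a subset $Y'$ such that
\begin{equation}\label{e: split}
\sigma(Y')\ge\frac{\sigma(Y)}3,\qquad I(v_{Y'})\ge I(v_Y)+\frac1{30B}.
\end{equation}
Applying this $h$ times, starting from $Y=\Z_q$, gives the contradiction.

Let $p(a)=\sigma_Y\{y:g(a+y)>\frac12\}$. We have $p(0)=1$. The mean of $p$ is less than $\frac12$, because $g>\frac12$ at fewer than $q/2$ points. Moreover,
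$$|p(a+t)-p(a)|\le\sigma_Y(Z_a)<\tfrac1{10}.$$
As $t$ generates $\Z_q$, there is an $a$ for which $p=p(a)$ lies in $[\frac25,\frac12]$. Put
$$Y_1=\{y\in Y:g(a+y)>\tfrac12\},\qquad Y_0=Y\setminus Y_1.$$
The set $Z_a$ has relative measure at most $\frac14$ in each of them. So the mean of $g(a+y)$ is at least $\frac12+\frac3{16}$ on $Y_1$ and at most $\frac12-\frac3{16}$ on $Y_0$. Hence
$$\frac38\le\Big|\sum_\theta\hat g(\theta)e(a\theta/q)\big(v_{Y_1}(\theta)-v_{Y_0}(\theta)\big)\Big|\le\sqrt{B\,I(v_{Y_1}-v_{Y_0})}.$$
Since $v_Y=pv_{Y_1}+(1-p)v_{Y_0}$, we obtain
\begin{align*}
pI(v_{Y_1})+(1-p)I(v_{Y_0})&=I(v_Y)+p(1-p)I(v_{Y_1}-v_{Y_0})\\
&\ge I(v_Y)+\frac6{25}\cdot\frac9{64B}.
\end{align*}
Thus \eqref{e: split} holds for $Y'=Y_0$ or for $Y'=Y_1$.
\end{proof}

\section{Construction of thin measures}

All our measures will be supported on a few translates of one set with small sumsets. We begin by choosing this set.

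\begin{lemma}\label{l: base}
There are a set $\Omega\subset\Z_q$ and a function $\chi$ with spectrum in $\Omega$ such that
$$\|\chi\|=1,\qquad\|\nu\chi\|\ge M^{-C},\qquad|r\Omega|\le M^{Cr}q/N\quad\text{for all }r\ge1.$$
\end{lemma}

\begin{proof}
Let $\Delta=\{\theta:w(\theta)\ge N/(2Mq)\}$. We have $\sum w\le M$, $\sum w^2\ge N/q$ and $w\le KN/q$. Therefore
$$\sum_{\theta\in\Delta}w(\theta)^2\ge\frac N{2q},\qquad \frac q{2K^2N}\le|\Delta|\le\frac{2M^2q}N.$$
By the Parseval identity and H\"older's inequality,
$$\frac N2\le\langle\nu,\nu_\Delta\rangle\le KN^{3/4}\Big(\sum_a|\nu_\Delta(a)|^4\Big)^{1/4}.$$
Let $\mathcal E$ be the number of solutions of $x_1+x_2=x_3+x_4$ in $\Delta$. The last sum is at most $q(KN/q)^4\mathcal E$. Using $2\le K\le M$, we get
$$\mathcal E\ge\frac{(q/N)^3}{16K^8}\ge M^{-C}|\Delta|^3.$$
Take $\Omega$ from Proposition \ref{p: BSG} and put $\chi=\nu_\Omega/\|\nu_\Omega\|$. The bound for $|r\Omega|$ follows from that for $|\Delta|$. Finally,
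$$\|\nu_\Omega\|^2\ge q|\Omega|\left(\frac N{2Mq}\right)^2\ge M^{-C}N,$$
while $\|\nu_\Omega\|=\langle\nu,\chi\rangle\le\sqrt N\,\|\nu\chi\|$.
\end{proof}

We fix these $\Omega$ and $\chi$. The next lemma turns a region where a function is large into a measure whose overlap function detects it.

\begin{lemma}\label{l: test}
Let $R\ge2$, let $\chi'$ be a translate of $\chi$, and let $f$, $H$ be functions on $\Z_q$ such that
$$\|f\|_A\le R,\qquad\|H\|_A\le R,\qquad\|H\chi'\|\ge\frac1R,\qquad\|fH\chi'\|\ge\frac1{20}\|H\chi'\|.$$
Then there are a set $\Gamma$ with $|\Gamma|\le R^C$ and a probability measure $\pi$ supported on $\Omega+\Gamma$ such that
$$\sum_\theta|\hat f(\theta)|\phi_\pi(\theta)\ge\frac1{100}.$$
\end{lemma}

\begin{proof}
Let $F_1=H/\|H\chi'\|$ and $F_2=fH/\|fH\chi'\|$. Then $\|F_i\|_A\le20R^3$, $\|F_i\chi'\|=1$ and $\langle fF_1\chi',F_2\chi'\rangle\ge\frac1{20}$.

We shrink the spectra by Maurey's sampling argument \cite{Pisier}. The function $F_i$ is the expectation of a random character multiplied by a number of modulus $\|F_i\|_A$. The average $F_i'$ of $r$ independent samples has variance at most $\|F_i\|_A^2/r$ at every point. So for some choice of the samples
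$$\|(F_i-F_i')\chi'\|\le20R^3/\sqrt r.$$
Take $r=\lceil(4000R^4)^2\rceil$, let $\Gamma$ consist of the sampled frequencies, and put $u_i=F_i'\chi'/\|F_i'\chi'\|$. The spectrum of $u_i$ lies in $\Omega+\Gamma$, and $\|u_i-F_i\chi'\|\le1/(100R)$. As $|f|\le R$, we get $|\langle fu_1,u_2\rangle|\ge\frac3{100}$.

Put $\pi=\frac q2(|\hat u_1|^2+|\hat u_2|^2)$. This is a probability measure on $\Omega+\Gamma$, and
$$\frac3{100}\le q\sum_{\theta,x}|\hat f(\theta)|\,|\hat u_1(x)|\,|\hat u_2(x+\theta)|\le2\sum_\theta|\hat f(\theta)|\phi_\pi(\theta).\qedhere$$
\end{proof}

\section{Majorants of exponential sums}\label{s: majorant}

\begin{proof}[Proof of Theorem \ref{t: majorant}]
Let $C_1,C_2,C_3,C_4$ be large absolute constants, chosen in this order. Put
$$k=C_1K^2,\qquad m=\lceil C_2k^2K^2\rceil,\qquad R=\exp\big(C_3K^2(K^2+\log M)\big).$$
Since $m\log R\ll K^8(K^2+\log M)$, it suffices to derive a contradiction from the assumption $N>R^{C_4m}$.

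We construct probability measures $\pi_1,\ldots,\pi_m$, each of them given by Lemma \ref{l: test} with this $R$. By Lemma \ref{l: base}, a convolution of at most $m$ such measures is supported on at most $M^{Cm}R^{Cm}q/N$ points, so it is thin. For $0\le j\le m$ write
$$S_j=\sum_{i\le j}\phi_{\pi_i},\qquad E_j=\{\theta:S_j(\theta)\ge k\sqrt m\}.$$
We require that
\begin{equation}\label{e: step}
\sum_{\theta\notin E_j}w(\theta)\phi_{\pi_{j+1}}(\theta)\ge\frac1{100}\qquad\text{for }0\le j<m.
\end{equation}

Assume that $\pi_1,\ldots,\pi_j$ have been chosen. Let $g=\nu_{E_j}$ and $f=\nu-g$. These functions are real, because $E_j=-E_j$. Also $\|f\|_A\le M\le R$, and $|\hat f|$ is the restriction of $w$ to the complement of $E_j$. Thus to obtain \eqref{e: step} it is enough to find $H$ and $\chi'$ satisfying the assumptions of Lemma \ref{l: test}.

\medskip\noindent\emph{Case 1.} $\|f\nu\chi\|\ge\frac1{20}\|\nu\chi\|$. By Lemma \ref{l: base} we may take $H=\nu$ and $\chi'=\chi$. This case always occurs for $j=0$, since then $f=\nu$ is integer valued.

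\medskip\noindent\emph{Case 2.} $\|f\nu\chi\|<\frac1{20}\|\nu\chi\|$. We first check that $g$ satisfies the assumptions of Lemma \ref{l: intermediate}. Let $\pi=\pi_1*\ldots*\pi_j$. By Lemma \ref{l: convolution}(ii), on $E_j$ we have $1-\phi_\pi\le C/k\le\frac12$. So Lemma \ref{l: thin} gives
$$\|g\|_A\le4K.$$
By \eqref{e: rho},
$$\sum_t\rho_\pi(t)\sum_{\theta\in E_j}w(\theta)|1-e(t\theta/q)|^2=2\sum_{\theta\in E_j}w(\theta)(1-\phi_\pi(\theta))\ll\frac Kk.$$
Since $\rho_\pi(0)\le\frac12$, the inner sum on the left is $\ll K/k$ for some $t\ne0$. For this $t$ and all $a$, the Cauchy--Schwarz inequality yields
$$|g(a+t)-g(a)|\le\sum_{\theta\in E_j}w(\theta)|1-e(t\theta/q)|\le\frac{CK}{\sqrt k}\le\frac14,$$
if $C_1$ is large. Furthermore,
$$\sum_a|g(a)|\le\sqrt q\,\|g\|\le\sqrt q\,\|\nu\|\le K\sqrt{qN}<q/4.$$

In the present case, the points where $|f|\ge\frac12$ contribute at most one hundredth of $\|\nu\chi\|^2$. At all other points of the support of $\nu$ we have $|g|>\frac12$. Hence for some sign $\epsilon$ the set $Y=\{y:\epsilon g(y)>\frac12\}$ satisfies
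$$\sum_{y\in Y}|\chi(y)|^2\ge\frac{\|\nu\chi\|^2}{3K^2}\ge M^{-C}.$$
Apply Lemma \ref{l: intermediate} to $\epsilon g$, with $B=4K$ and with $\sigma$ proportional to $|\chi|^2$ on $Y$. Writing $G=\epsilon g-\frac12$, we obtain a translate $\chi'$ of $\chi$ for which
$$\sum_{y:\,|G(y)|\le1/4}|\chi'(y)|^2\ge\delta,\qquad\text{where}\quad\delta=M^{-C}\exp(-CK^2).$$

Put $s=7\log(2/\delta)$ and $H=\exp(-sG^2)$. Then
$$\|H\|_A\le\exp(s\|G\|_A^2)\le\exp(25sK^2),\qquad\|H\chi'\|^2\ge\delta\exp(-s/8).$$
As $s\ll K^2+\log M$, we have $\|H\|_A\le R$ and $\|H\chi'\|\ge1/R$ if $C_3$ is large. The points where $|G|\ge\frac38$ contribute to $\|H\chi'\|^2$ at most
$$\exp(-9s/32)\le\frac\delta2\exp(-s/8)\le\frac12\|H\chi'\|^2.$$
At the remaining points $\frac18<\epsilon g<\frac78$. Since $\nu$ is integer valued, $|f|>\frac18$ there. It follows that $\|fH\chi'\|^2\ge\frac1{128}\|H\chi'\|^2$, so Lemma \ref{l: test} applies. This completes the construction.

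\medskip
Now we add the inequalities \eqref{e: step}. For fixed $\theta$, the sequence $S_j(\theta)$ is nondecreasing with increments at most $1$. Thus
\begin{align*}
\sum_{j<m:\ \theta\notin E_j}\phi_{\pi_{j+1}}(\theta)&\le\min\{S_m(\theta),\,k\sqrt m+1\}\\
&\le2k\sqrt m\,\min\{1,S_m(\theta)/\sqrt m\}.
\end{align*}
By Lemma \ref{l: convolution}(i) and Lemma \ref{l: thin}, applied to $\pi=\pi_1*\ldots*\pi_m$,
$$\frac m{100}\le Ck\sqrt m\sum_\theta w(\theta)\phi_\pi(\theta)\le CkK\sqrt m,$$
where $C$ does not depend on $C_1,\ldots,C_4$. For large $C_2$ this contradicts the choice of $m$.
\end{proof}

\section{Products on the unit circle}

\begin{proof}[Proof of Theorem \ref{t: main}]
Let $X=\max D$. Only one factor in \eqref{e: P} has a zero or a pole at a primitive $X$th root of unity. As $P$ is a polynomial, it follows that $\Phi_X$ divides $P$. Hence $\varphi(X)\le n$, and so $N\le X\le2n^2$.

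Put $\nu(\pm d)=j_d$ for $d\in D$, and $\nu=0$ elsewhere. Let
$$T(x)=\sum_a\nu(a)e(ax),\qquad U(x)=2\log L_P-2\log|P(e(x))|.$$
Then $U\ge0$. The expansion $-2\log|1-e(x)|=\sum_{l\ne0}e(lx)/|l|$ shows that $U_0=2\log L_P$ and that, in $L^2$,
$$U(x)-U_0=\sum_{l\ge1}\frac{T(lx)}l.$$
Let $y=(2JN)^2$ and let $Q$ be the product of the primes not exceeding $y$. By M\"obius inversion,
$$\sum_{k\mid Q}\frac{\mu(k)}k\big(U(kx)-U_0\big)=T(x)+V(x),\qquad V(x)=\sum_{l>1,\ (l,Q)=1}\frac{T(lx)}l.$$
Every $l$ in the last sum exceeds $y$. So the $L^2$ norm of $V$ is at most
$$\sum_a|\nu(a)|\Big(\sum_{l>y}\frac1{l^2}\Big)^{1/2}\le\frac{2JN}{\sqrt y}=1.$$
In particular, all Fourier coefficients of $|V|$ have modulus at most $1$. Since $U\ge0$, we have $|T|\le W$ almost everywhere, where
$$W(x)=|V(x)|+\sum_{k\mid Q}\frac{U(kx)+U_0}k.$$

By Mertens' estimate,
$$W_0\le1+4\log L_P\prod_{p\le y}\Big(1+\frac1p\Big)\ll(1+\log L_P)\log(2JN).$$
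For $t>0$, with $\tau$ denoting the number of divisors,
$$|W_{\pm t}|\le1+\sum_{kl\mid t}\frac{|\nu(t/kl)|}{kl}\le1+J\sum_{r\mid t,\ r\ge t/X}\frac{\tau(r)}r.$$
If $t\le X^2$, then the last sum is at most $(t/\varphi(t))^2\ll(\log\log(n+100))^2$. If $t>X^2$, then every $r$ in it exceeds $\sqrt t$, so it is at most $\tau(t)^2/\sqrt t\ll1$.

We may therefore apply Theorem \ref{t: majorant} to $\nu$, whose support has $2N$ elements, with $K=C\lambda$ and $M=K+W_0$. Because $\log\log(2JN+2)\ll\lambda$, we have
$$\log M\ll\lambda+\log(2+\log L_P),$$
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: cases}]
By Theorem \ref{t: main},
$$\log(2+\log L_P)\ge\frac{\log N}{C\lambda^8}-\lambda^2.$$
In (i) we have $\lambda\ll_B(\log\log N)^2$, which gives the stated bound for $L_P$. Since $\log(n+1)\ll(\log N)^B$, the bound for $A_P\ge L_P/(n+1)$ follows after decreasing $c$.

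In (ii) we have $\lambda=(\log N)^{o(1)}$, and the claim is immediate.

In (iii) we have $L_P\le(n+1)n^B$. Hence $\log(2+\log L_P)\ll_B\lambda$ and $\log N\ll_B\lambda^{10}\ll_B(\log\log n)^{20}$.
\end{proof}

\end{document}
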